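\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{example*}{Example}

\newcommand{\Mbar}{\overline{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ca}{\check\alpha}

\begin{document}

\title[Quantum K-theory of $G/B$ in all genera]{Finiteness and a functional equation for the quantum K-theory of $G/B$ in all genera}
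\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Twisting by the logarithmic de Rham complex gives a one-parameter deformation of the K-theoretic Gromov--Witten classes of a flag manifold $G/B$. We prove that, in every genus, the generating series of these classes is rational in the Novikov variables and satisfies a functional equation for the Weyl group. After multiplication by an explicit factor built from the Hodge bundle, it becomes a polynomial whose Newton polytope is a permutohedron. The proof identifies the series, over the whole moduli space of stable curves, with the motivic Chern class of an Eisenstein series.
\end{abstract}

\maketitle

Fix a complex semisimple group $G$, assumed simply connected, and write $X=G/B$ for its flag manifold. Fix also $g\geq 0$ and $n\geq 1$ with $2g-2+n>0$. This article concerns the classes
\[
 \HH_d=\phi_*\big(\OO^{\vir}\otimes\lambda_{-y}(\Omega^{\vir}_{\log})\big)\ \in\ K_G(\Mbar_{g,n}\times X^n)[[y]].
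\]
Here $\phi\colon\Mbar_{g,n}(X,d)\to\Mbar_{g,n}\times X^n$ is given by stabilization and evaluation, and $\Omega^\vir_{\log}$ is the virtual cotangent bundle with logarithmic poles along the boundary. At $y=0$ these classes encode all the primary and ancestor invariants of quantum K-theory. The higher powers of $y$ record the remaining exterior powers of the cotangent bundle, as in the Hirzebruch genus.

Put $\HH=\sum_d\HH_dQ^d$ and $x^d=y^{|d|}Q^d$. Let $\EE$ be the Hodge bundle, and set
\[
 \xi(x)=\frac{(1-y^{-1}x)\,(1-yx)^{n-1}\,\lambda_{-x}(\EE^\vee)\,\lambda_{-yx}(\EE)}{1-x}.
\]

\begin{thm*}
The series $\NN=\prod_{\beta>0}\xi(x^\beta)\cdot\HH$, where $\beta$ runs over the positive coroots, is a polynomial in the Novikov variables. Its Newton polytope is the permutohedron $(2g-1+n)\sum_{\beta>0}[0,\beta]$. For each simple reflection $s_i$ it satisfies
\[
 \RR_i\NN=x_i^{2g+n}\,s_i(\RR_i\NN),\qquad \RR_i=(1-yx_i)^{1-n}\prod_{j=1}^n(1+x_i\TT_{i,j}),
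\]
where $\TT_{i,j}$ is the Demazure--Lusztig operator at the $j$th marked point.
\end{thm*}

See Theorem~\ref{t.main}. In particular, for each $g$ and $n$, an explicit finite set of degrees determines all the others. For ordinary quantum K-theory the conclusion takes a simple form (Corollary~\ref{c.K}): the series $\prod_i(1-Q_i)\cdot\HH|_{y=0}$ is a polynomial, and each of its degrees satisfies $\langle\alpha_i,d\rangle\leq 2g+n$ for every simple root $\alpha_i$.

Our starting point is the theorem of Anderson, Chen and Tseng that the quantum K-product of $G/P$ is finite \cite{act}; see also Kato \cite{kato}, Chow and Leung \cite{cl}, and the earlier cases in \cite{bm,bcmp}. Combined with \cite{bclm}, it implies that the three-point, genus zero series is a polynomial divided by $\prod(1-Q_i)$. This is the form of finiteness that makes sense for all $g$ and $n$. The signs of the structure constants have since been determined \cite{bcmp-pos}. All of these results concern rational curves, where the spaces of stable maps are smooth orbifolds. In positive genus the spaces are singular and have components of excess dimension, and the finite-difference equations used in \cite{act} belong to the genus zero theory.

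Twisting by the virtual cotangent bundle goes back to Coates and Givental \cite{cg} and to Fantechi and G\"ottsche \cite{fg}. The nearest rationality theorems we know are for virtual Euler characteristics and Hirzebruch genera of Quot schemes of a fixed curve or surface \cite{op,lim}, and for the higher genus cohomological theory of the Hilbert scheme of points in the plane \cite{pt}.

The proof has three steps. First, we regard a map to $X$ as a Borel reduction of the trivial $G$-bundle, and let the bundle vary. This removes all obstructions. For a fixed smooth curve, the resulting smoothness appears in the work of Campbell \cite{campbell}. It follows that $\HH_d$ is the restriction of the motivic Chern class of an open variety $Y_d$, which parametrizes reductions over \emph{smooth} curves only. Thus the virtual class, with all its boundary contributions, can be studied by cutting $Y_d$ into pieces.

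Second, the generating series of the $Y_d$ is an Eisenstein series. We prove its functional equation by reducing to bundles of rank two and applying Serre duality. This method is classical: see Harder \cite{harder}, Laumon \cite{laumon}, Braverman and Gaitsgory \cite{bg}, and especially Kapranov \cite{kapranov}, who carried it out in a ring of motives for a fixed curve. We need it in families and with level structure at the marked points, so we give the details.

Third, as in the classical theory, a series supported in the effective cone and symmetric under the Weyl group has finite support. Finiteness is therefore a consequence of the functional equation. The main new ingredient is the passage in \S\ref{s.red} from Eisenstein series to virtual classes on $\Mbar_{g,n}$.

The theorem covers every Lie type, but only complete flags. Partial flag varieties would require residues of the Eisenstein series, and we do not treat them. We also make no claim about positivity.

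\section{Background}

\subsection{Roots and weights}\label{s.roots}

Let $\alpha_1,\ldots,\alpha_r$ be the simple roots, $\ca_i$ the simple coroots, $\varpi_i$ the fundamental weights, and $W$ the Weyl group. We identify $H_2(X,\ZZ)$ with the coroot lattice $\check\Lambda$. For $d=\sum d_i\ca_i$, put $|d|=\sum d_i$, and write $d\geq0$ if all $d_i\geq 0$. Let $\check\rho$ be half the sum of the positive coroots.

For $h>0$, the affine reflections
\begin{equation}\label{e.dot}
 d\mapsto s_id+h\ca_i
\end{equation}
generate the action of $W$ with center $h\check\rho$. We use the standard description of the permutohedron
\[
 \Pi_h=\sum_{\beta>0}[0,h\beta]
\]
in terms of this action. It is the convex hull of the orbit of $0$, and it is also the intersection of all the images of the real cone $\{d\geq0\}$.

We work with formal series $\sum_{d\in\check\Lambda}a_dx^d$ whose coefficients lie in a $\ZZ((y))$-module. Here $x^d=y^{|d|}Q^d$ and $x_i=x^{\ca_i}=yQ_i$. The reflection $s_i$ acts by $x^d\mapsto x^{s_id}$ and fixes the coefficients. An \emph{$i$-string} is a coset of $\ZZ\ca_i$ in $\check\Lambda$. A series is \emph{$i$-finite} if it has finitely many nonzero terms on each $i$-string. Rational functions of $x^\beta$, for $\beta>0$, are expanded in nonnegative powers of $x^\beta$.

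\subsection{Flag varieties}

Let $P_i\supset B$ be the minimal parabolic subgroup attached to $\alpha_i$. Write $\tau_i\colon X\to G/P_i$ for the projection and $\Omega_i$ for its relative cotangent bundle. The \emph{Demazure--Lusztig operator} is
\[
 \TT_i=(1-y\Omega_i)\,\tau_i^*\tau_{i*}-y .
\]
Since $\tau_{i*}(1-y\Omega_i)=1+y$, we have $(\TT_i-1)(\TT_i+y)=0$. So $\TT_i$ is invertible once $y$ is.

The same formula applies to any bundle with fiber $X$ and structure group $G$. On a fiber product of $n$ such bundles, $\TT_{i,j}$ denotes the operator acting on the $j$th factor. Operators with different $j$ commute.

\subsection{Quantum K-theory and moduli spaces}

All moduli spaces are stacks. Let $\fM$ be the stack of prestable $n$-pointed curves of genus $g$, and let $\st\colon\fM\to\Mbar_{g,n}$ be stabilization. We use $\pi$ for universal curves and put $\omega_{\log}=\omega_\pi(p_1+\cdots+p_n)$. The singular curves form a normal crossings divisor in $\fM$, and the logarithmic tangent complex of $\fM$ is $R\pi_*\omega_{\log}^{-1}[1]$.

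The stack $\Mbar_{g,n}(X,d)$ has the perfect obstruction theory $(R\pi_*f^*T_X)^\vee$ relative to $\fM$. This defines $\OO^\vir$ \cite{lee}. We put
\[
 \Omega^\vir_{\log}=(R\pi_*f^*T_X)^\vee-(R\pi_*\omega_{\log}^{-1})^\vee .
\]
For a vector bundle, $\lambda_t(V)=\sum t^p[\bigwedge^pV]$, and for a difference, $\lambda_t(V-V')=\lambda_t(V)/\lambda_t(V')$. This completes the definition of $\HH_d$. It vanishes unless $d\geq 0$.

\subsection{Motivic Chern classes}

Let $H$ be a connected linear algebraic group. An \emph{$H$-variety} will mean a reduced quasi-projective scheme with an $H$-action and a linearized ample line bundle. Let $S$ be a smooth $H$-variety.

There is an assignment $Z\mapsto\mu[Z]\in K_H(S)[y^{\pm1}]$, defined for $H$-varieties $Z$ over $S$, with two properties.
\begin{itemize}
\item It is additive over decompositions into invariant locally closed subsets.
\item Suppose $Z$ is the complement of an invariant simple normal crossings divisor $D$ in a smooth $H$-variety $\overline Z$ of pure dimension $m$, and that $Z\to S$ extends to a proper map $a\colon\overline Z\to S$. Then
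\begin{equation}\label{e.mu}
 \mu[Z]=y^{-m}\,a_*\lambda_{-y}\big(\Omega_{\overline Z}(\log D)\big).
\end{equation}
\end{itemize}
Indeed, the motivic Chern class $MC_y$ of \cite{bsy}, in its equivariant form \cite{amss,frw}, is additive and takes the value $a_*(\lambda_y(\Omega_{\overline Z}(\log D))\otimes\OO(-D))$ on such a $Z$. We take $\mu$ to be the Grothendieck dual of $MC_{-1/y}$.

A bijective morphism of varieties is an isomorphism over a dense open set. By additivity and noetherian induction, bijective equivariant morphisms over $S$ therefore preserve $\mu$.

We need \eqref{e.mu} for slightly more general compactifications.

\begin{lemma}\label{l.orb}
Let $(\WW,D)$ be a separated toroidal Deligne--Mumford stack with an $H$-action, whose coarse space $\overline W$ is an $H$-variety proper over $S$. Suppose that the coarse space $W^\circ$ of $\WW\smallsetminus D$ is smooth of pure dimension $m$. Then $\mu[W^\circ]$ is the pushforward of $y^{-m}\lambda_{-y}(\Omega_\WW(\log D))$ to $S$.
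\end{lemma}

\begin{proof}
Let $c\colon\WW\to\overline W$ be the coarse moduli map. Let $b\colon\widetilde W\to\overline W$ be an equivariant log resolution which is an isomorphism over $W^\circ$. It suffices to extend the identification over $W^\circ$ to an isomorphism
\[
 Rb_*\Omega^p_{\widetilde W}(\log)\cong c_*\Omega^p_\WW(\log D).
\]
The right side is a torsion-free sheaf, so an extension is unique. It is thus automatically equivariant, and may be constructed \'etale locally on $\overline W$. Write $\WW=[V/\Gamma]$, with $\Gamma$ finite and $V$ a toroidal variety with interior $V^\circ$.

We use two facts from \cite{saito}. The graded de Rham functor on mixed Hodge modules commutes with proper pushforward. If $j$ is an open immersion of a smooth variety, the $p$th graded piece for $j_*\QQ$ is, up to a shift, the derived pushforward of $\Omega^p(\log)$ from a log resolution.

For $V^\circ\subseteq V$, a toroidal resolution shows that this graded piece is $\Omega^p_V(\log)$, because logarithmic forms pull back to logarithmic forms and toric singularities are rational. Now $j_*\QQ_{W^\circ}$ is the $\Gamma$-invariant part of the pushforward of $j_*\QQ_{V^\circ}$ along the finite map $V\to V/\Gamma$. Taking graded de Rham complexes gives the required isomorphism.
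\end{proof}

\section{The space of Borel reductions}\label{s.red}

\subsection{Varying the bundle}

Choose a faithful representation $U$ of $G$. Consider the stack of triples $(C,p_\bullet,E)$, where $(C,p_\bullet)$ is a stable curve and $E$ is a $G$-bundle on it. It is smooth over $\Mbar_{g,n}$, since $H^2(C,\operatorname{ad}E)=0$. Let $\mathfrak B$ be the open substack where $E_U\otimes\omega_{\log}^3$ is globally generated and has no $H^1$. It contains the trivial bundles.

Choosing bases of $H^0(\omega_{\log}^3)$ and $H^0(E_U\otimes\omega^3_{\log})$ presents $\mathfrak B$ as $[S_0/H]$, where $H$ is a product of two general linear groups and $S_0$ is a smooth $H$-variety. Indeed, $S_0$ is affine over a locally closed subscheme of a relative Quot scheme, because a $G$-structure on a vector bundle is a section of a bundle with affine fiber $GL(U)/G$.

Let $S\to S_0$ be the bundle with fiber $X^n$ which parametrizes points $b_j\in(E/B)_{p_j}$, for $1\leq j\leq n$. Let $S^\circ\subseteq S$ be the locus where $C$ is smooth. The trivial bundle defines a morphism
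\[
 \iota\colon\Mbar_{g,n}\times[X^n/G]\to[S/H].
\]
The pullback $\iota^*\colon K_H(S)\to K_G(\Mbar_{g,n}\times X^n)$ commutes with each $\TT_{i,j}$.

A section $\sigma$ of $E/B$ determines a line subbundle of the bundle associated to each fundamental representation $V_{\varpi_i}$. The \emph{degree} of $\sigma$ is the element $d\in\check\Lambda$ for which these subbundles have degrees $-d_i$. Let $Y_d$ be the $H$-variety parametrizing a point of $S_0$ with $C$ smooth, together with a section of degree $d$. It maps to $S^\circ$ by $b_j=\sigma(p_j)$. Since $S_0$ is of finite type, $Y_d$ is empty when some $d_i$ is sufficiently negative.

Although $Y_d$ lies over $S^\circ$, its class $\mu[Y_d]$ is taken on all of $S$. The next proposition says that this extension accounts for every degenerate stable map.

\begin{proposition}\label{p.compare}
There is a unit $u\in K_G(\Mbar_{g,n})((y))$ such that, for all $d\in\check\Lambda$,
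\[
 \HH_d=y^{2|d|}\,u\cdot\iota^*\mu[Y_d].
\]
\end{proposition}

\begin{proof}
Put $\mathfrak N=\fM\times_{\Mbar_{g,n}}S_0$. Its points consist of a point of $S_0$ and a prestable curve $\widetilde C$ with stabilization $C$. Let $\YY_d\to\mathfrak N$ parametrize the degree $d$ sections $\sigma$ of $\st^*(E/B)$ for which $\widetilde C\to E/B$ is a stable map.

The stack $\YY_d$ is proper over $S_0$. To see this, take the limit of a one-parameter family as a stable map to $E/B$. By separatedness of $\Mbar_{g,n}$, the stabilization of the completed family of domains is the given family of curves $C$. The two resulting maps to that family agree generically, hence everywhere. So $\YY_d$ is closed in a stack of relative stable maps of fixed degree. In particular, it is a Deligne--Mumford stack whose coarse space is projective over $S_0$ \cite{av}.

Next we show that $\YY_d$ is smooth over $\fM$. Let $T$ be the vertical tangent bundle of $E/B$. Then $\YY_d\to\mathfrak N$ has the perfect obstruction theory $(R\pi_*\sigma^*T)^\vee$, and $\mathfrak N$ is smooth over $\fM$. The obstruction space of $\YY_d$ over $\fM$ is therefore the cokernel of the composite
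\[
 T_{S_0/\Mbar_{g,n}}\longrightarrow H^1(C,\operatorname{ad}E)=H^1(\widetilde C,\st^*\operatorname{ad}E)\longrightarrow H^1(\widetilde C,\sigma^*T).
\]
The first arrow is surjective because $S_0\to\mathfrak B$ is smooth. The second is surjective because $\sigma^*T$ is a quotient of $\st^*\operatorname{ad}E$ and $\widetilde C$ is a curve. Thus $\YY_d$ is smooth over $\fM$ of the expected dimension, and its virtual structure sheaf is $\OO_{\YY_d}$. By Riemann--Roch, $\dim\YY_d=e+2|d|$, with $e$ independent of $d$.

The locus $D\subset\YY_d$ where $\widetilde C$ is singular is consequently a normal crossings divisor, and its complement is $Y_d$. In K-theory,
\begin{equation}\label{e.cot}
 \Omega_{\YY_d}(\log D)=(R\pi_*\sigma^*T)^\vee-(R\pi_*\omega_{\log}^{-1})^\vee+\Omega_{S_0/\Mbar_{g,n}}.
\end{equation}
Let $a\colon\YY_d\to S$ be the evaluation map. Lemma~\ref{l.orb} gives
\begin{equation}\label{e.push}
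 a_*\lambda_{-y}\big(\Omega_{\YY_d}(\log D)\big)=y^{e+2|d|}\mu[Y_d].
\end{equation}

The base change of $[\YY_d/H]$ along $\iota$ is $[\Mbar_{g,n}(X,d)/G]$, with its usual obstruction theory over $\fM$. As a morphism between smooth stacks, $\iota$ has a refined Gysin map $\iota^!$. Gysin maps commute with virtual pullbacks and with proper pushforward \cite{qu}. Hence $\iota^!\OO_{\YY_d}=\OO^\vir$ and $\iota^*a_*=\phi_*\iota^!$. Apply $\iota^*$ to \eqref{e.push} and use \eqref{e.cot}. This proves the proposition, with
\begin{equation}\label{e.u}
 u=y^e/\lambda_{-y}(\iota^*\Omega_{S_0/\Mbar_{g,n}}).\qedhere
\end{equation}
\end{proof}

\subsection{Three operations}

We next compute the effect on $\mu$ of the constructions needed in \S\ref{s.rank}. For $h\in\ZZ$, put
\[
 [h]=\frac{y^{-h}-1}{y^{-1}-1},\qquad\text{and let}\qquad
 \zeta(t)=\frac{\lambda_{-t/y}(\EE^\vee)\,\lambda_{-t}(\EE)}{(1-t)(1-t/y)}.
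\]
Then
\begin{equation}\label{e.xi}
 \xi(x)=(1-y^{-1}x)(1-yx)^n\,\zeta(yx).
\end{equation}

Let $Z$ be an $H$-variety over $S^\circ$. Write $C_Z$ for the curve over $Z$, and $C_Z^\circ$ for the complement of its marked points. Symmetric powers are taken relative to $Z$. Let $T_{i,j}Z$ be the variety of pairs $(z,b)$, where $b\in(E/B)_{p_j}$ is different from $b_j(z)$ but has the same image in $(E/P_i)_{p_j}$. It maps to $S^\circ$ by replacing $b_j(z)$ with $b$.

\begin{lemma}\label{l.ops}
Let $Z$ be an $H$-variety over $S^\circ$.
\begin{enumerate}
\item If $V$ is an equivariant vector bundle of rank $h$ on $Z$, then $\mu[\PP V]=[h]\,\mu[Z]$.
\item We have $\mu[T_{i,j}Z]=y^{-1}\TT_{i,j}\,\mu[Z]$.
\item We have
\[
 \sum_m\mu[\Sym^mC_Z]\,t^m=\zeta(t)\mu[Z],\qquad
 \sum_m\mu[\Sym^mC^\circ_Z]\,t^m=(1-t)^n\zeta(t)\mu[Z].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By additivity we may assume that $Z$ is smooth and connected. Choose $(\overline Z,D)$ as in \eqref{e.mu}.

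(1) After an equivariant modification of $\overline Z$ along $D$, the bundle $V$ extends to $\overline Z$. The pushforward of $\lambda_{-y}$ of the relative cotangent bundle of $\PP V$ is $1+y+\cdots+y^{h-1}$. Now apply \eqref{e.mu}.

(2) Let $\tau\colon S\to S'$ be the $\PP^1$-bundle which replaces $b_j$ by its image in $(E/P_i)_{p_j}$. Then $Z\times_{S'}S$ is the disjoint union of $T_{i,j}Z$ and a copy of $Z$. Compactify it by $\overline Z\times_{S'}S$. Flat base change gives
\[
 \mu[Z\times_{S'}S]=y^{-1}(1-y\Omega_\tau)\,\tau^*\tau_*\mu[Z],
\]
and subtracting $\mu[Z]$ proves the claim.

(3) Since $\overline Z$ maps to $S$, the curve $C_Z$ extends to a stable curve $\mathcal C\to\overline Z$. Near a node it has the equation $vv'=f$, where $f$ vanishes only along $D$ and so is a monomial up to a unit. The fiber power $\mathcal C^m$ over $\overline Z$ is therefore toroidal, with boundary the preimage of $D$. Its logarithmic cotangent bundle is an extension of the sum of the $m$ relative dualizing sheaves by $\Omega_{\overline Z}(\log D)$.

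Apply Lemma~\ref{l.orb} to the quotient stack $[\mathcal C^m/\mathfrak S_m]$, whose interior has the smooth coarse space $\Sym^mC_Z$. By the K\"unneth formula, the invariant part of the cohomology of the relative logarithmic forms is the $m$th graded symmetric power of
\[
 \pi_*\OO\oplus R^1\pi_*\OO\oplus\pi_*\omega_\pi\oplus R^1\pi_*\omega_\pi=\OO\oplus\EE^\vee\oplus\EE\oplus\OO.
\]
The middle two summands are odd, and the last two carry one power of $y$. Taking into account the factor $y^{-m}$ in \eqref{e.mu}, the generating series of these symmetric powers is $\zeta(t)$. The bundles involved come from $S$, so the projection formula gives the first identity. The second follows by stratifying $\Sym^mC_Z$ according to the multiplicities at the $n$ marked points.
\end{proof}

\section{The operator $\RR_i$}\label{s.rank}

In this section $i$ is fixed. Recall that $\RR_i=(1-yx_i)^{1-n}\prod_j(1+x_i\TT_{i,j})$.

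\begin{proposition}\label{p.rank}
The series $\xi(x_i)\HH$ and $\RR_i\,\xi(x_i)\HH$ are $i$-finite, and
\[
 \RR_i\,\xi(x_i)\HH=x_i^{2g+n}\,s_i\big(\RR_i\,\xi(x_i)\HH\big).
\]
\end{proposition}

\begin{proof}
Write $\nu[Z]=u\cdot\iota^*\mu[Z]$. The rules of Lemma~\ref{l.ops} hold for $\nu$, and Proposition~\ref{p.compare} says that
\[
 \HH=\sum_d y^{|d|}\nu[Y_d]\,x^d .
\]
Every assertion can be checked on one $i$-string at a time. We fix a string and let $d$ range over it. Put $\kappa=2g-2+n$.

\smallskip\noindent\emph{Step 1: bundles of rank two.}
The string is a degree for sections of $E/P_i$. Let $Z$ be the $H$-variety parametrizing a point of $S^\circ$ together with a section of $E/P_i$ of this degree which passes through the images of $b_1,\ldots,b_n$.

The weight spaces of $\varpi_i$ and $\varpi_i-\alpha_i$ in $V_{\varpi_i}$ span a $P_i$-submodule, whose projectivization is $P_i/B$. It gives a rank two bundle $V$ on $C_Z$, of degree $\langle\alpha_i,d\rangle-2d_i$ on each curve. Each $b_j$ gives a line $\ell_j\subset V_{p_j}$. In these terms, $Y_d$ parametrizes the line subbundles $L\subset V$ of degree $-d_i$ such that $L_{p_j}=\ell_j$ for all $j$.

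Let $V'\subset V$ be the subsheaf of sections whose value at each $p_j$ lies in $\ell_j$. Let $F_d\to Z$ be the reduced relative Quot scheme of invertible subsheaves $L\subset V'$ of degree $-d_i$. Let $F_d^\circ\subseteq F_d$ be the open subset where $L\to V$ vanishes at no $p_j$. By Riemann--Roch,
\[
 \chi(L^{-1}\otimes V')=\langle\alpha_i,d\rangle-\kappa=:\chi_d.
\]

\smallskip\noindent\emph{Step 2: saturation.}
A point of $F_d^\circ$ is uniquely of the form $L(-D)$, where $L$ is a point of $Y_{d-m\ca_i}$ and $D$ is an effective divisor of degree $m$ on $C^\circ$. By Lemma~\ref{l.ops}(3),
\begin{equation}\label{e.Fo}
 \sum_d y^{|d|}\nu[F^\circ_d]\,x^d=(1-yx_i)^n\zeta(yx_i)\,\HH.
\end{equation}

Now take an arbitrary point of $F_d$. Let $L$ be its saturation in $V$, and let $J=\{j: L_{p_j}\neq\ell_j\}$. Then $L\cap V'=L(-\sum_{j\in J}p_j)$, so the point is uniquely of the form $L(-\sum_{j\in J}p_j-D)$ with $D$ effective on $C$. If $D$ has degree $m$, the possible $L$ are parametrized by $(\prod_{j\in J}T_{i,j})\,Y_{d-(m+|J|)\ca_i}$. Parts (2) and (3) of Lemma~\ref{l.ops} give
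\begin{equation}\label{e.F}
 \mathsf F:=\sum_d y^{|d|}\nu[F_d]\,x^d=\zeta(yx_i)\prod_{j=1}^n(1+x_i\TT_{i,j})\,\HH .
\end{equation}

\smallskip\noindent\emph{Step 3: large degree.}
The section $p_1$ provides equivariant Poincar\'e bundles, and identifies each component of the relative Picard scheme of $C_Z$ with $\Pic^0(C_Z/Z)$. Put $\theta=\nu[\Pic^0(C_Z/Z)]$.

The subsheaves $L\subset V'$ for which $L\to V$ vanishes at $p_j$ for all $j\in J$ are those contained in a certain subsheaf $V'_J\subseteq V'$ of colength $|J|$. For $d_i\gg0$, all the groups $H^1(L^{-1}\otimes V'_J)$ vanish, since $Z$ is of finite type. The corresponding loci in $F_d$ are then projective bundles over the Picard scheme. By inclusion--exclusion, and because $n\geq1$,
\[
 \nu[F_d^\circ]=\sum_J(-1)^{|J|}\,[\chi_d-|J|]\,\theta=y^{-\chi_d}\,\frac{(1-y)^n}{y^{-1}-1}\,\theta .
\]
Adding $\ca_i$ to $d$ increases $\chi_d$ by $2$. So the coefficients of \eqref{e.Fo} eventually form a geometric progression with ratio $y^{-1}$. Multiplying by $1-y^{-1}x_i$ and using \eqref{e.xi}, we conclude that $\xi(x_i)\HH$ is $i$-finite.

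\smallskip\noindent\emph{Step 4: Serre duality.}
For a line bundle $L$ of degree $-d_i$, put $L^\dagger=L^{-1}\otimes\det V'\otimes\omega_C^{-1}$. It has degree $-d_i'$, where
\[
 d'=d-\chi_d\,\ca_i=s_id+\kappa\,\ca_i .
\]
Since $V'$ has rank two, Serre duality gives
\[
 H^1(L^{-1}\otimes V')^*\cong H^0((L^\dagger)^{-1}\otimes V').
\]
Stratify $\Pic^{-d_i}(C_Z/Z)$ by the value $h$ of $h^0(L^{-1}\otimes V')$, and identify it with $\Pic^{-d'_i}(C_Z/Z)$ by $L\mapsto L^\dagger$. Over a reduced stratum, $F_d$ and $F_{d'}$ are the projectivizations of vector bundles of ranks $h$ and $h-\chi_d$. The identity $[h]-y^{-\chi_d}[h-\chi_d]=[\chi_d]$ holds for every $h$. Summing over the strata,
\[
 \nu[F_d]-y^{-\chi_d}\,\nu[F_{d'}]=[\chi_d]\,\theta .
\]
Multiply by $y^{|d|}x^d$ and sum over the string. Since $|d'|=|d|-\chi_d$, we obtain
\[
 \mathsf F-x_i^{\kappa}\,s_i(\mathsf F)=\frac{\theta}{y^{-1}-1}\sum_d\big(y^{|d'|}-y^{|d|}\big)x^d .
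\]

The right side is a difference of two-sided geometric series with ratios $y^{-1}x_i$ and $yx_i$. It is therefore annihilated by $c(x_i)=(1-y^{-1}x_i)(1-yx_i)$. As $c(x_i)=x_i^2c(x_i^{-1})$, it follows that
\[
 c(x_i)\mathsf F=x_i^{\kappa+2}\,s_i\big(c(x_i)\mathsf F\big).
\]
On our string the support of the left side is bounded below, and that of the right side is bounded above. So both are finite. Finally, \eqref{e.xi} and \eqref{e.F} give $c(x_i)\mathsf F=\RR_i\,\xi(x_i)\HH$.
\end{proof}

\section{Finiteness}

We now let $i$ vary. Recall that $\NN=\prod_{\beta>0}\xi(x^\beta)\cdot\HH$.

\begin{theorem}\label{t.main}
The series $\NN$ is a polynomial in $Q_1,\ldots,Q_r$ with coefficients in $K_G(\Mbar_{g,n}\times X^n)[[y]]$, and its Newton polytope is $\Pi_{2g-1+n}$. For each $i$, the series $\RR_i\NN$ is also a polynomial, and
\begin{equation}\label{e.fe}
 \RR_i\NN=x_i^{2g+n}\,s_i(\RR_i\NN).
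\end{equation}
\end{theorem}

\begin{proof}
Since $y^{-1}x^\beta=y^{|\beta|-1}Q^\beta$, no negative powers of $y$ occur when $\NN$ is written in the variables $Q$.

Fix $i$, and let $\Xi_i$ be the product of the $\xi(x^\beta)$ over the positive coroots $\beta\neq\ca_i$. Each such $\beta$ involves a simple coroot other than $\ca_i$, so $\Xi_i$ is $i$-finite. It is invariant under $s_i$, which permutes these coroots. The $i$-finite series supported where $d_k\geq0$ for $k\neq i$ form a ring, on which $s_i$ acts as an automorphism. The coefficients of $\Xi_i$ come from $\Mbar_{g,n}$, so they commute with the $\TT_{i,j}$. Multiplying Proposition~\ref{p.rank} by $\Xi_i$, we see that $\NN$ and $\RR_i\NN$ are $i$-finite and that \eqref{e.fe} holds.

Consider an $i$-string on which $\NN$ is nonzero. Let $d_-$ and $d_+$ be the lowest and highest degrees of $\NN$ on it. In the equation
\[
 (1-yx_i)^{n-1}\cdot\RR_i\NN=\prod_{j=1}^n(1+x_i\TT_{i,j})\cdot\NN,
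\]
the two multipliers are polynomials in $x_i$ of degrees $n-1$ and $n$. Both have invertible constant and leading coefficients. So the lowest and highest degrees of $\RR_i\NN$ on the string are $d_-$ and $d_++\ca_i$. Comparing highest degrees in \eqref{e.fe} gives
\[
 d_+=s_id_-+h\,\ca_i,\qquad h=2g-1+n .
\]
Thus the reflection \eqref{e.dot} preserves the segment $[d_-,d_+]$.

Let $\Delta$ be the convex hull of the support of $\NN$. We have shown that each reflection \eqref{e.dot} carries the support into $\Delta$. Hence $\Delta$ is invariant under the action of $W$ with center $h\check\rho$. It lies in the cone $\{d\geq0\}$, so $\Delta\subseteq\Pi_h$ by \S\ref{s.roots}. This proves that $\NN$ is a polynomial, and therefore so is each $\RR_i\NN$.

To see that $\Delta=\Pi_h$, it remains to check that the constant term $\HH_0$ of $\NN$ is nonzero. At $y=0$ it is the pushforward of $\lambda_{-1}(\EE\boxtimes\Omega_X)$ along the diagonal of $X^n$. Push it forward to $\Mbar_{g,n}\times X$, and restrict to a point of $\Mbar_{g,n}$ and a torus-fixed point of $X$. The result is $\prod(1-e^{\gamma})^g$, where $\gamma$ runs over the cotangent weights. This is nonzero.
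\end{proof}

The functional equation has no limit at $y=0$, because the substitution $x_i=yQ_i$ degenerates. It nevertheless gives a further bound on the degrees in ordinary quantum K-theory.

\begin{corollary}\label{c.K}
The series
\[
 \prod_{i=1}^r(1-Q_i)\cdot\sum_{d\geq0}Q^d\,\phi_*\OO^\vir_{\Mbar_{g,n}(X,d)}
\]
is a polynomial with coefficients in $K_G(\Mbar_{g,n}\times X^n)$. Every degree $d$ occurring in it lies in $\Pi_{2g-1+n}$ and satisfies $\langle\alpha_i,d\rangle\leq 2g+n$ for all $i$.
\end{corollary}

\begin{proof}
Write all series in the variables $Q$. Modulo $y$, we have $\xi(x_i)\equiv1-Q_i$, while $\xi(x^\beta)\equiv1$ if $\beta$ is not simple, and $\RR_i\equiv1$. So the displayed series is the reduction of both $\NN$ and $\RR_i\NN$.

Let $a_d$ be the coefficient of $Q^d$ in $\RR_i\NN$, and put $d^*=s_id+(2g+n)\ca_i$. Equation \eqref{e.fe} says that
\[
 a_d=y^{\langle\alpha_i,d\rangle-2g-n}\,a_{d^*}.
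\]
Since $a_{d^*}$ is a power series in $y$, the class $a_d$ vanishes modulo $y$ whenever the exponent is positive.
\end{proof}

We also record the consequence for numerical invariants.

\begin{corollary}\label{c.num}
Forget the action of $G$. For every $\gamma\in K(\Mbar_{g,n}\times X^n)$, the series $\sum_dQ^d\,\chi(\gamma\cdot\HH_d)$ is a rational function of $y,Q_1,\ldots,Q_r$. For a suitable $k>0$, its denominator divides a product of factors
\[
 1-y^k,\qquad 1-y^{|\beta|-1}Q^\beta,\qquad 1-(y^{|\beta|}Q^\beta)^k,\qquad 1-(y^{|\beta|+1}Q^\beta)^k,
\]
where $\beta$ runs over the positive coroots.
\end{corollary}

\begin{proof}
By Proposition~\ref{p.compare} and Theorem~\ref{t.main}, $u^{-1}\NN$ is a polynomial in $Q$ and $y^{\pm1}$. Write $\HH=u\prod_\beta\xi(x^\beta)^{-1}\cdot u^{-1}\NN$, and compute the Euler characteristic by Riemann--Roch on the inertia stack \cite{toen}. There, for a vector bundle $V$, the class $\lambda_{-t}(V)$ becomes $\prod(1-t\epsilon e^{v})$, where the $\epsilon$ are roots of unity and the $v$ are nilpotent. Its inverse is a rational function of $t$ with poles at roots of unity. Apply this to $\EE$, to $\EE^\vee$, and to the bundle in \eqref{e.u}. There is no pole along $y=0$, since each $\HH_d$ is a power series in $y$.
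\end{proof}

\begin{example*}
Take $X=\PP^1$ and $(g,n)=(0,3)$. Over the trivial bundle with three distinct lines $\ell_j$, the fiber of $F_d^\circ$ is empty for $d=0$ and a point for $d=1$. For $d\geq2$ it is the complement of three independent hyperplanes in $\PP^{2d-2}$. Taking ranks in \eqref{e.Fo} gives
\[
 \operatorname{rank}\HH=(1-y)^3\,\frac{(1-yQ)\,\big(Q-y(2-y)Q^2\big)}{(1-Q)(1-y^2Q)^2}.
\]
So both factors of the predicted denominator occur, and $\NN$ has degree $2=2g-1+n$. At $y=0$ the formula reduces to $Q/(1-Q)$: the K-theoretic invariant with three point insertions equals $1$ in every positive degree.
\end{example*}

\end{document}
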